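\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\bP}{\mathbf P}
\newcommand{\gap}{\text{\tt gap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\one}{\mathbf 1}
\newcommand{\lra}{\leftrightarrow}

\begin{document}
\title{Exact exponential relaxation rates of 2D Potts models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gheissari and Lubetzky proved that Glauber dynamics for the $q$-state Potts model on the $n\times n$ torus has inverse spectral gap at least $e^{cn}$, both at the critical point when $q>4$ and at all low temperatures. We find the exact exponential rate in both cases. At criticality it is the inverse correlation length of the disordered phase. At low temperature it is twice the surface tension $\tau$. For $q>4$ the rate therefore doubles as soon as $\beta$ exceeds $\beta_c$. For $q\le4$ our estimates are uniform as $\beta\downarrow\beta_c$, and give $\log\gap^{-1}\sim2\tau n$ whenever $\tau n\gg(\log n)^3$. The proofs do not use monotonicity of the dynamics, which fails for $q\geq3$.
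\end{abstract}
\maketitle

\section{Introduction}

The $q$-state Potts model on a finite graph weights a coloring $\sigma$ of the vertices by $e^{\beta}$ for each monochromatic edge. The associated random cluster (FK) model, with $p=1-e^{-\beta}$, weights an edge set $\omega$ by $[p/(1-p)]^{|\omega|}q^{k(\omega)}$, where $k(\omega)$ counts clusters. On $\Z^2$ the transition occurs at $\beta_c=\log(1+\sqrt q)$~\cite{BD}. It is continuous for $q\le4$~\cite{DST} and discontinuous for $q>4$~\cite{DGHMT}. Throughout, $q\ge2$ is an integer.

Heat-bath Glauber dynamics resamples each spin, at rate one, from its conditional law given the others. Gheissari and Lubetzky~\cite{GL} studied its spectral gap on the torus $\T=(\Z/n\Z)^2$. At $\beta_c$ they proved that $\gap^{-1}$ is at most polynomial for $q=3$, at most quasi-polynomial for $q=4$, and at least $e^{cn}$ for $q>4$. They also proved $\gap^{-1}\gtrsim e^{cn}$ for all $q$ and $\beta>\beta_c$. Their constants $c$ are not sharp, and the matching upper bound $e^{Cn}$ from canonical paths has a constant that does not see the phase transition.

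We identify these constants. Let $\pi^0_{\Z^2,p}$ be the free infinite-volume FK measure, let $p^*$ be dual to $p$, and set
\begin{equation}\label{eq:m}
m(p)=\lim_{k\to\infty}-\frac1k\log\pi^0_{\Z^2,p}(0\lra ke_1)\,,\qquad m_c=m(p_c)\,,\qquad \tau=\tau(\beta)=m(p^*)\,.
\end{equation}
For $q>4$, the number $m_c$ is the inverse correlation length of the disordered phase, and it is positive by~\cite{DGHMT,DST}. For $\beta>\beta_c$, the number $\tau>0$ is the surface tension between two ordered phases.

\begin{maintheorem}\label{thm:crit}
Let $q>4$. Glauber dynamics for the critical Potts model on $(\Z/n\Z)^2$ satisfies
\[
n^{-C}e^{m_cn}\lesssim\gap^{-1}\le e^{m_cn+o(n)}
\]
for an absolute constant $C$. The same bounds hold for Swendsen--Wang dynamics, and for Glauber and Chayes--Machta dynamics for the critical FK model.
\end{maintheorem}

The known comparison inequalities show that, up to polynomial factors, Potts Glauber dynamics is the slowest of these four chains. Its upper bound thus implies the other three, but does not follow from them. Theorem~\ref{thm:crit} shows that cluster moves give no gain in the exponential rate at $\beta_c$.

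\begin{maintheorem}\label{thm:low}
Let $q\geq2$ and let $I$ be a compact subinterval of $(\beta_c,\infty)$. If $q\le4$, then $I$ may be any bounded subinterval of $(\beta_c,\infty)$. There is $C=C(q,I)$ such that, for all $\beta\in I$ and $n\ge3$ with $\tau n\ge(\log n)^3$, Glauber dynamics for the Potts model on $(\Z/n\Z)^2$ satisfies
\[
\big|\log\gap^{-1}-2\tau n\big|\le C\big(\sqrt{\tau n}\,\log n+(\log n)^3\big)\,.
\]
\end{maintheorem}

For $q\le4$ the critical window consists of those $\beta$ for which $\tau n=O(1)$. Theorem~\ref{thm:low} gives the leading order of $\log\gap^{-1}$ from any fixed low temperature to within a polylogarithmic factor of this window.

\begin{corollary}
For every $q\ge2$ and $\beta>0$, Potts Glauber dynamics on $(\Z/n\Z)^2$ satisfies
\[
R(\beta):=\lim_{n\to\infty}\frac1n\log\gap^{-1}=\begin{cases}0&\beta<\beta_c\,,\\ m_c&\beta=\beta_c\,,\\ 2\tau(\beta)&\beta>\beta_c\,.\end{cases}
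\]
Moreover, $R(\beta)\to2R(\beta_c)$ as $\beta\downarrow\beta_c$.
\end{corollary}

The cases $\beta<\beta_c$, and $\beta=\beta_c$ with $q\le4$ (where $m_c=0$), were already known; see~\cite[\S1]{GL}. The last assertion is the left-continuity of $m$, which follows from~\eqref{eq:inf} below.

\begin{remark}
Since $\gap^{-1}-1\lesssim t_{\rm mix}\lesssim n^2\gap^{-1}$, both theorems hold for the mixing time. Our results stop short of the polynomial prefactors of the exponentials. They do not cover the window $|\beta-\beta_c|\asymp1/n$ for $q>4$, nor do they improve the bounds of~\cite{GL} at $\beta_c$ for $q\le4$.
\end{remark}

The upper bounds come from interpolating between two independent configurations, one column at a time, across two thin seams. Only the one-time marginals of the interpolation need to be controlled, so the cost of the seams is paid once and not at every step. At low temperature each seam costs $e^{\tau n}$. At $\beta_c$ we draw the second configuration from the disordered phase, and the two seams together cost $e^{m_cn}$.

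\subsection{Related work}
For the Ising model at a fixed $\beta>\beta_c$, the sharp exponential rate goes back to Martinelli~\cite{M94} and to Cesi, Guadagni, Martinelli and Schonmann~\cite{CGMS}, who treated free boundary conditions. Those proofs also sweep thin strips across the system, and they rely on monotonicity of the dynamics. So does the recent polynomial bound of Ganguly and Gheissari~\cite{GG} under plus boundary conditions.

For large $q$, Borgs, Chayes and Tetali~\cite{BCT} proved $\log\gap^{-1}\asymp n^{d-1}$ in every dimension $d\ge2$, for Glauber dynamics at $\beta\ge\beta_c$ and for Swendsen--Wang at $\beta_c$. Gheissari and Sinclair~\cite{GS} extended the lower bound to non-integer large $q$ and to a window of width $o(1/n)$. In two dimensions, \cite{GL} removed the assumption that $q$ is large. None of these works determines the constant in the exponent.

The factor of two between $R(\beta_c)$ and $R(\beta_c+)$ reflects wetting: at $\beta_c$, an interface between two colors splits into two order--disorder interfaces. See~\cite{MMRS} for large $q$ and Dober, Glazman and Ott~\cite{DGO} for all $q>4$. We do not use these results.

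Several of our tools adapt earlier ones. Lemma~\ref{lem:strip} is the recursion of Lubetzky and Sly~\cite{LS}, in the form given for Potts models in~\cite[\S3.1]{GL}. Lemma~\ref{lem:hybrid} is a variant of the multicommodity flow method~\cite{Sin}. Lemma~\ref{lem:equil} is a version, uniform in $\beta$, of Alexander's ratio mixing and power-law bounds~\cite{A98,A01}.

\section{Preliminaries}

Distances and diameters are in the $\ell^\infty$ norm, and $\Lambda_r=[-r,r]^2\cap\Z^2$. The constants $c,C>0$ may change from line to line. They depend only on $q$ and, in \S\ref{sec:low}, on $I$. We always take $n$ large. See~\cite{Gr} for the standard facts below.

\subsection{Potts and random cluster models}
For a finite graph $G$, write $\mu_G$ and $\pi_G$ for the Potts and FK measures, and $\bP_G$ for their Edwards--Sokal coupling. We drop the subscript when $G=\T$. Under $\bP_G$, each monochromatic edge is open independently with probability $p$ given $\sigma$, and the clusters have independent uniform colors given $\omega$.

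We use freely the FKG inequality and monotonicity in boundary conditions. In particular, if $H\subset G$ then $\pi_G$ dominates $\pi_H$ on the edges of $H$. Superscripts $0$ and $1$ denote free and wired boundary conditions.

\subsubsection*{Removing a set}
For a vertex set $V$, let $I_V$ be the event that all edges between $V$ and its complement are closed. Given $I_V$, the restrictions of $(\sigma,\omega)$ to $V$ and to $G-V$ are independent, with laws $\bP_V$ and $\bP_{G-V}$.

\subsubsection*{Pinning a set}
For $S\subset\T$, let $\pi^S$ be the FK measure on the edges not contained in $S$, with all of $S$ wired together. For $X\in[q]^S$, let $E_X$ be the decreasing event that no open path of such edges joins two differently colored sites of $S$. Given $\sigma_S=X$, these edges have law $\pi^S(\cdot\mid E_X)$, and
\begin{equation}\label{eq:pin}
\mu(\sigma_S=X)=\mu(\sigma_S\equiv1)\,e^{-\beta b(X)}\,\pi^S(E_X)\,,
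\end{equation}
where $b(X)$ counts the bichromatic edges in $S$. Let $O_S$ be the event that the set $E(S)$ of edges contained in $S$ is entirely open. If $S$ is connected, then $\pi^S$ is given by $\pi(\cdot\mid O_S)$, and
\begin{equation}\label{eq:open}
\pi_G(O_S)=q\,p^{|E(S)|}\mu_G(\sigma_S\equiv1)\,.
\end{equation}

\subsubsection*{Connectivities}
By FKG the two-point function along an axis is supermultiplicative, so
\begin{equation}\label{eq:inf}
m(p)=\inf_{k,r}-\tfrac1k\log\pi^0_{\Lambda_r,p}(0\lra ke_1)\,.
\end{equation}
Thus $m$ is nonincreasing and upper semicontinuous, hence left-continuous. Reflecting a connection from $0$ to $x$ in an axis-parallel line through $x$ gives
\begin{equation}\label{eq:decay}
\pi^0_{\Z^2,p}(0\lra x)\le e^{-m(p)\|x\|_\infty}\,.
\end{equation}

\subsubsection*{RSW estimates on the torus}
The \emph{lift} of $\omega$ is its periodic extension to $\Z^2$. The diameter of a cluster of $\omega$ always means the diameter of a corresponding cluster of the lift, and may be infinite. Let $G_w$ be the event that all clusters have diameter at most $w$.

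\begin{lemma}\label{lem:rsw}
At $p_c$ we have $\pi(G_w)\ge\exp(-C(n/w)^2)$ for $C\le w\le n$, and $\pi(G_n^c)\ge c$.
\end{lemma}
\begin{proof}
By Euler's formula on the torus, the laws of $\omega$ and of its dual, shifted by $(\frac12,\frac12)$, agree up to a factor $q$. Squares are therefore crossed with probability at least $c$.

The lift of $\pi$ is positively associated and invariant under the symmetries of $\Z^2$. For any such measure, \cite[Theorem~1]{KT} bounds the probability of crossing a rectangle in the long direction from below by $\psi_\rho$ of the probability of crossing it in the short direction. Here $\psi_\rho$ is a homeomorphism of $[0,1]$ depending only on the aspect ratio $\rho$. Hence rectangles of bounded aspect ratio have long open crossings with probability at least $c$, and likewise long dual crossings. The first fact gives $\pi(G_n^c)\ge c$.

Now cover $\T$ by $O((n/w)^2)$ boxes of side about $w/10$. By FKG, with probability at least $\exp(-C(n/w)^2)$ each of them is surrounded by a dual circuit in the concentric box three times as large. This implies $G_w$.
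\end{proof}

\subsection{Dynamics}
The spectral gap of Glauber dynamics is the infimum of $\mathcal E(f)/\Var_\mu f$, where
\[
\mathcal E(f)=\sum_x\mu\big[\Var(f\mid\sigma_{\T\setminus\{x\}})\big]\,.
\]
For a set $S$ of configurations, let $\partial S\subset S$ consist of those that can leave $S$ in one update. Taking $f=\one_S$ gives
\begin{equation}\label{eq:cheeger}
\gap\lesssim n^2\,\frac{\mu(\partial S)}{\mu(S)\mu(S^c)}\,,
\end{equation}
and the same holds for FK Glauber dynamics with $\pi$ in place of $\mu$.

We use two known comparisons. First, on $\T$ and at a fixed $\beta$, the gaps of Swendsen--Wang, Chayes--Machta and FK Glauber dynamics agree up to factors $n^{O(1)}$, and the gap of Potts Glauber dynamics is at most $n^{O(1)}$ times each of them (\cite{U13,U14,BS}; see~\cite[\S2.4]{GL}).

Second, suppose that $U=U_1\cup U_2$ carries a boundary condition. The gap in $U$ is then at least half the product of two quantities: the gap of the block dynamics with blocks $U_1,U_2$, and the smallest gap in $U_1$ or $U_2$ under any boundary condition~\cite[Proposition~3.4]{M99}.

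\section{Upper bounds by interpolation}

The two lemmas of this section hold at every temperature. A \emph{strip} is a union of consecutive columns of $\T$.

Consider a rectangle with $\ell$ rows and $\lceil\ell/4\rceil+1$ columns, and the FK measure on the edges that meet it, with all exterior vertices wired together. Let $a(w)$ be the minimum over $\ell\le w$ of the probability that no open path inside the rectangle joins its left and right sides. Closing $\ell$ edges shows that
\begin{equation}\label{eq:a-trivial}
a(w)\ge e^{-Cw}\,.
\end{equation}

\begin{lemma}\label{lem:strip}
Glauber dynamics in a strip of at most $w\le n/10$ columns, under any boundary condition, has inverse gap at most $(C/a(w))^{C\log n}$.
\end{lemma}
\begin{proof}
If $U$ is the strip, cover it by two rectangles $U_1,U_2$ of $\lceil3n/4\rceil$ rows each, with two overlaps of nearly equal height. If $U$ is a rectangle with longer side $L\ge24$, cover it by two rectangles $U_1,U_2$ in which that side has length $\lceil2L/3\rceil$. After $O(\log n)$ such steps all rectangles have bounded size. It thus suffices to show that each two-block dynamics has gap at least $c\,a(w)^2$.

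Take two configurations in $U$ and update $U_1$ in both. The two FK configurations used for the update are distributed as the wired measure of $U_1$ conditioned on decreasing events. Reveal them edge by edge, together with a wired sample $\bar\omega$, using common uniform variables, so that both lie below $\bar\omega$. Stop once all edges meeting $U\setminus U_1$, or meeting its $\bar\omega$-cluster inside $U$, have been revealed.

With probability at least $a(w)^2$, this cluster crosses no overlap and so avoids $U\setminus U_2$. The rest of $U_1$ is then separated from the cluster by closed edges, and has the same conditional law in both copies. We may therefore make the two spin configurations agree on $U\setminus U_2$, and a subsequent update of $U_2$ couples them. Hence the copies couple by time one with probability at least $c\,a(w)^2$.
\end{proof}

Call two disjoint strips $A,B$ \emph{$w$-separated} if the rest of $\T$ consists of two strips of $w$ columns, one on each side. We call these two strips the \emph{seams}.

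\begin{lemma}\label{lem:hybrid}
Let $w\le n/30$ and $0<\psi\le1$. Let $\nu$ be a probability measure on $[q]^{\T}$ with $\psi\nu\le\mu$, such that
\begin{equation}\label{eq:seam}
\mu(\sigma_A=X,\sigma_B=Y)\ge\psi\,\mu(\sigma_A=X)\,\nu(\sigma_B=Y)
\end{equation}
for all $w$-separated $A,B$ and all $X,Y$. Then $\gap^{-1}\le\psi^{-1}\big(C/a(2w+1)\big)^{C\log n}$.
\end{lemma}
\begin{proof}
Let $X\sim\mu$ and $Y\sim\nu$ be independent. For $0\le k\le n-2w$, define $\sigma^k$ to equal $Y$ on the columns $1,\dots,k$ and $X$ on the columns $k+w+1,\dots,n-w$. Sample its remaining spins from $\mu$ given these. Put $\sigma^{-1}=X$ and $\sigma^{n-2w+1}=Y$. By the hypotheses, the law of each $\sigma^k$ is at most $\mu/\psi$.

The configurations $\sigma^k$ and $\sigma^{k+1}$ agree outside a deterministic set $U$ of at most $2w+1$ columns, which forms one strip or two non-adjacent strips. So $f_U=\mu(f\mid\sigma_{U^c})$ takes the same value at both, and
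\[
\mathbb E\big(f(\sigma^k)-f(\sigma^{k+1})\big)^2\le\frac4\psi\,\mu\big[(f-f_U)^2\big]\le\frac4\psi\Big(\frac C{a(2w+1)}\Big)^{C\log n}\mathcal E(f)\,.
\]
The last step is Lemma~\ref{lem:strip}; with two strips, the conditional dynamics is a product chain. By independence, $\Var_\mu f\le\mathbb E(f(X)-f(Y))^2$. Telescoping and applying Cauchy--Schwarz costs a further factor $n^2$.
\end{proof}

\section{The exact rate at a discontinuous phase transition}

In this section $q>4$ and $\beta=\beta_c$. By the comparison inequalities, Theorem~\ref{thm:crit} follows from the upper bound for Potts Glauber dynamics and the lower bound for FK Glauber dynamics.

\subsection{Upper bound}

\subsubsection*{Proof idea}
We take $\nu$ to be the disordered phase. Whatever the spins on $A$, the strip $B$ can be cut off from them at a cost no greater than when $A$ is monochromatic. Positivity of the transfer matrix reduces this cost to a ratio of partition functions of a single thin cylinder. That ratio is bounded below by the probability of \emph{one} dual circuit, although there are two seams.

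\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:crit}]
Let $w=2\lceil n^{3/4}\rceil$ and $g=w/2$. Let $\nu$ be the law of $\sigma$ under $\bP(\cdot\mid G_g)$, so that $\pi(G_g)\nu\le\mu$. Fix $w$-separated $A,B$, and let $B^+$ be $B$ together with $g$ columns on each side.

\emph{Step 1: removing the dependence on $X$.} For $B\subset V\subset B^+$, let $J_V$ be the event that $\sigma_B=Y$ and every site of $V$ is connected to $B$ inside $V$. The events $I_V\cap J_V$ are disjoint, since on $I_V\cap J_V$ the set $V$ is the union of the clusters meeting $B$. Their union contains $\{\sigma_B=Y\}\cap G_g$. By FKG,
\[
\bP(I_V\mid\sigma_A=X)=\pi^A(I_V\mid E_X)\ge\pi(I_V\mid O_A)=\pi(I_V)\frac{\pi_{\T-V}(O_A)}{\pi(O_A)}\ge\kappa\,\pi(I_V)\,,
\]
where $\kappa=\pi_{\T-B^+}(O_A)/\pi(O_A)$. Given $I_V$, the event $J_V$ has probability $\bP_V(J_V)$ whether or not we condition on $\sigma_A$. Summing over $V$ gives
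\begin{equation}\label{eq:step1}
\mu(\sigma_B=Y\mid\sigma_A=X)\ge\kappa\,\bP(\sigma_B=Y,\,G_g)=\kappa\,\pi(G_g)\,\nu(\sigma_B=Y)\,.
\end{equation}

\emph{Step 2: reduction to a thin cylinder.} For a coloring $x$ of a column, let $e(x)$ be its number of monochromatic edges. Define
\[
v(x)=e^{\beta e(x)/2}\,,\qquad u(x)=\one\{x\equiv1\}\,,\qquad T(x,y)=v(x)\,v(y)\prod_{i}e^{\beta\one\{x_i=y_i\}}\,.
\]
The matrix $T$ is positive definite, because the $q\times q$ matrix $(e^{\beta\one\{i=j\}})$ is. Let $\lambda$ be its largest eigenvalue, and let $s$ be the number of columns of $A$. The graph $\T-B^+$ is a cylinder of $s+2g$ columns, so~\eqref{eq:open} yields
\[
\kappa=\frac{\mu_{\T-B^+}(\sigma_A\equiv1)}{\mu(\sigma_A\equiv1)}=\frac{\langle u,T^gv\rangle^2\,\operatorname{Tr}T^n}{\langle v,T^{s+2g-1}v\rangle\,\langle u,T^{n-s+1}u\rangle}\,.
\]
We have $\operatorname{Tr}T^n\ge\lambda^n$, and $\langle z,T^kz\rangle\le\lambda^{k-g}\langle z,T^gz\rangle$ for all $z$ and $k\ge g$. The powers of $\lambda$ cancel, leaving
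\begin{equation}\label{eq:step2}
\kappa\ge\frac{\langle u,T^gv\rangle^2}{\langle v,T^gv\rangle\langle u,T^gu\rangle}=\frac{\mu_K(\sigma_L\equiv1)\,\mu_K(\sigma_R\equiv1)}{\mu_K(\sigma_{L\cup R}\equiv1)}\,.
\end{equation}
Here $K$ is the cylinder with $g+1$ columns, and $L,R$ are its end columns.

\emph{Step 3: a single dual circuit.} Given $O_L\cap O_R$, both ends have color $1$ with probability at most $1/q$. Hence $p^{2n}\mu_K(\sigma_{L\cup R}\equiv1)\le q^{-1}\pi_K(O_L\cap O_R)$, and~\eqref{eq:open} and~\eqref{eq:step2} give
\[
\kappa\ge\frac1q\,\frac{\pi_K(O_L)\,\pi_K(O_R)}{\pi_K(O_L\cap O_R)}\,.
\]
Let $D$ be the event that $L$ is not connected to $R$. Condition on the cluster $V$ of $L$ and on the edges inside it. If $V$ avoids $R$, then $O_R$ has conditional probability $\pi_{K-V}(O_R)\le\pi_K(O_R)$. Thus $\pi_K(O_L\cap O_R\cap D)\le\pi_K(O_L)\pi_K(O_R)$, and so
\[
\kappa\ge q^{-1}\,\pi_K(D\mid O_L\cap O_R)\,.
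\]

Fix $\delta>0$. By~\eqref{eq:inf} there are $k,r$ with $\pi^0_{\Lambda_r}(0\lra ke_2)\ge e^{-(m_c+\delta)k}$. As $p_c$ is self-dual, the dual configuration in any box of radius $r$ in the middle of $K$ dominates $\pi^0_{\Lambda_r}$. Chaining $\lfloor n/k\rfloor$ dual connections and at most $k$ single dual edges produces a dual circuit around $K$, which implies $D$. By FKG, $\kappa\ge c^k e^{-(m_c+\delta)n}$ for large $n$. Since $\delta$ is arbitrary, $\kappa\ge e^{-m_cn-o(n)}$, uniformly in $A$ and $B$.

By~\eqref{eq:step1} and Lemma~\ref{lem:rsw}, the hypotheses of Lemma~\ref{lem:hybrid} hold with $\psi=e^{-m_cn-o(n)}$. By~\eqref{eq:a-trivial}, the other factor in its conclusion is $\exp(O(n^{3/4}\log n))$.
\end{proof}

\subsection{Lower bound}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:crit}]
Let $S=G_{n-3}$. By Lemma~\ref{lem:rsw}, both $\pi(S)$ and $\pi(S^c)$ are at least $c$. By~\eqref{eq:cheeger}, it suffices to show that $\pi(\partial S)\lesssim n^Ce^{-m_cn}$.

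We first claim that for every induced subgraph $G\subset\T$, every vertex $x$ of $G$ and every $d\le n-3$,
\begin{equation}\label{eq:cluster}
\pi_G(\text{the cluster of $x$ has diameter }d)\le n^6e^{-m_cd}\,.
\end{equation}
Cutting $\T$ along one horizontal and one vertical dual circle gives one of $n^2$ planar boxes $H$. A cluster $V$ of diameter at most $n-3$ lies, together with all edges that meet it, in some such $H$. Since $I_V$ is decreasing, $\pi_G(I_V)\le\pi_{G\cap H}(I_V)$. Given $I_V$, the law inside $V$ is the same under both measures. So $V$ is at least as likely to be the cluster of $x$ under $\pi_{G\cap H}$ as under $\pi_G$.

For a fixed $H$, summing over $V$ gives at most the $\pi_{G\cap H}$-probability that some two points at distance $d$ are connected. This is at most $n^4e^{-m_cd}$, by~\eqref{eq:decay} and domination by $\pi^0_{\Z^2}$. Summing over $H$ proves~\eqref{eq:cluster}.

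Now let $\omega\in S$, and suppose that opening an edge $xy$ leaves $S$. Then $x$ and $y$ lie in different clusters. Indeed, otherwise their common cluster and the edge $xy$ would lie in one box $H$, and no diameter would change. The diameters $d_1,d_2\le n-3$ of the two clusters must satisfy $d_1+d_2\ge n-3$.

Apply~\eqref{eq:cluster} to the cluster $V$ of $x$ in $\T$, and then to the cluster of $y$ in $\T-V$. Summing over $xy$, $d_1$ and $d_2$ gives $\pi(\partial S)\le2n^{16}e^{-m_c(n-3)}$.
\end{proof}

\section{The exact rate at low and near-critical temperatures}\label{sec:low}

We now work in the setting of Theorem~\ref{thm:low}. In particular $1/n\le\tau\le C$. With a constant $C_0$ to be fixed in Lemma~\ref{lem:equil}, put
\[
h=\lceil C_0\tau^{-1}\log n\rceil\,,\qquad w=\lfloor\sqrt{n/\tau}\rfloor\,.
\]
The assumption $\tau n\ge(\log n)^3$ gives $h=o(w)$ and $w=o(n)$. Also, $\tau w$ and $n/w$ are both of order $\sqrt{\tau n}$.

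\subsection{Equilibrium estimates}
Write $\phi$ for FK measures on subgraphs of $\Z^2$ at the dual parameter $p^*<p_c$. Our only input is that, for some $c_0=c_0(q,I)>0$ and all $r\ge1$,
\begin{equation}\label{eq:H}
\phi^1_{\Lambda_{2r}\setminus\Lambda_r}\big(\text{no open path crosses the annulus}\big)\ge c_0\,,
\end{equation}
where both boundaries of the annulus are wired. For $q\le4$, this holds at $p_c$ by the RSW estimates of~\cite{DST}, and hence at every $p^*<p_c$. For any $q$ and $p^*<p_c$, it follows from the bound $\phi^1_{\Lambda_r}(0\lra\partial\Lambda_r)\le e^{-cr}$ of~\cite[Theorem~1.2]{DRT}. By monotonicity in $p^*$, it is then uniform over compact $I$.

\begin{lemma}\label{lem:equil}
The following bounds hold under $\pi$, and also under $\pi^S$ when $S$ avoids the region that is left unconditioned.
\begin{enumerate}[(i)]
\item Let $F$ be a rectangle with sides at most $n/4$. Given all edges at distance more than $h+1$ from $F$, the probability that $F$ contains a dual-open path of diameter at least $d$ is at most $n^Ce^{-\tau d}$.
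\item Let $x$ be a dual vertex, $i\in\{1,2\}$ and $1\le k\le n/10$. Given all edges at distance more than $3k$ from $x$, the probability that $x$ is dual-connected to $x+ke_i$ within that distance is at least $n^{-C}e^{-\tau k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We pass to the dual model $\phi$. Let $F\subset F'$ be rectangles such that the wired annulus between them has no crossing with probability at least $\alpha$. Then, for every increasing event $E$ that depends only on $F$,
\begin{equation}\label{eq:ratio}
\alpha\,\phi^1_{F'}(E)\le\phi^1_{F'}(E,\text{ no crossing})\le\phi^0_{F'}(E)\,.
\end{equation}
For the second inequality, condition on the cluster of $\partial F'$; what remains is a subgraph of $F'$ with free boundary conditions.

Let $\theta(r)=\phi^0_{\Z^2}(0\lra\partial\Lambda_r)$. By~\eqref{eq:m} and~\eqref{eq:decay}, we have $\theta(r)\le8re^{-\tau r}$ and $\log\theta(r)=-\tau r+o(r)$. By~\eqref{eq:H} and~\eqref{eq:ratio},
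\begin{equation}\label{eq:two-sided}
c_0\theta(r)\le\phi^0_{\Lambda_{2r}}(0\lra\partial\Lambda_r)\le\phi^1_{\Lambda_{2r}}(0\lra\partial\Lambda_r)\le c_0^{-1}\theta(r)\,.
\end{equation}

Let $F$ have sides at most $M$, where $M\ge n$, and let $F'$ be its neighborhood of radius $h_M=\lceil C_0\tau^{-1}\log M\rceil$. A crossing of the annulus passes through one of $O(M+h_M)$ sites halfway across it. By~\eqref{eq:two-sided} with $r=\lfloor h_M/5\rfloor$, a crossing has probability at most $C(M+h_M)h_MM^{-C_0/5}$. This is at most $\frac12$ for a suitable $C_0$, since $\tau\ge1/n$. So~\eqref{eq:ratio} gives
\begin{equation}\label{eq:decouple}
\phi^1_{F'}(E)\le2\phi^0_{\Z^2}(E)\,.
\end{equation}
Taking $M=n$ and using~\eqref{eq:decay} proves (i).

For (ii), set $b(k)=-\log\theta(k)-\tau k$ and $k'=2k+h_{2kn}+1$. A path from $0$ to $x\in\partial\Lambda_{k'}$ joins each of $0$ and $x$ to distance $k$. By~\eqref{eq:decouple}, $\theta(k')\le16k'\theta(k)^2$, and hence
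\[
b(k')\ge2b(k)-C\log(kn)\,.
\]
Iterate $k\mapsto k'$ from $k_0=k\le n$. The iterates satisfy $2^i\le k_i\le2^in^3$, so $2^{-i}b(k_i)\ge b(k)-C\log n$. The left side tends to $0$ as $i\to\infty$, because $b(k_i)=o(k_i)$. Therefore $\theta(k)\ge n^{-C}e^{-\tau k}$ for all $k\le n$.

By~\eqref{eq:two-sided} and symmetry, some $y$ on the right side of $\Lambda_j$ then satisfies $\phi^0_{\Lambda_{2j}}(0\lra y)\ge n^{-C}e^{-\tau j}$. Reflecting in the vertical line through $y$ and using FKG gives $\phi^0_{\Lambda_{4j}}(0\lra2je_1)\ge n^{-C}e^{-2\tau j}$. An odd length costs one more edge. This proves (ii).
\end{proof}

\subsection{Upper bound}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:low}]
We first bound $a(\cdot)$. In the rectangle that defines it, split a central vertical dual line into $O(\log n)$ segments. Choose them so that each has length either $1$ or at most $1/100$ of its distance to the ends of the line. Lemma~\ref{lem:equil}(ii) and FKG give
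\begin{equation}\label{eq:a-low}
a(2w+1)\ge\exp\big(-C\tau w-C(\log n)^2\big)\,.
\end{equation}

We next verify~\eqref{eq:seam} with $\nu=\mu$. Fix $w$-separated $A,B$. Let $k_S$ be the number of clusters meeting $S$, so that $\mu(\sigma_S\equiv1)=\pi[q^{-k_S}]$. The function $q^{-k_S}$ is increasing and $k_{A\cup B}\le k_A+k_B$. By FKG,
\[
\mu(\sigma_{A\cup B}\equiv1)\ge\mu(\sigma_A\equiv1)\,\mu(\sigma_B\equiv1)\,.
\]
So~\eqref{eq:pin} gives
\[
\frac{\mu(\sigma_A=X,\sigma_B=Y)}{\mu(\sigma_A=X)\,\mu(\sigma_B=Y)}\ge\frac{\pi^{A\cup B}(E_{(X,Y)})}{\pi^A(E_X)\,\pi^B(E_Y)}\,.
\]

Define $E'_X\supset E_X$ by forbidding only those paths that stay within distance $3w/4$ of $A$, and define $E'_Y$ likewise with $B$. Let $D$ be the event that no open path crosses the middle third of either seam. These three events are decreasing, and their intersection is contained in $E_{(X,Y)}$. By FKG, the last ratio is at least
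\begin{equation}\label{eq:three}
\frac{\pi^{A\cup B}(E'_X)}{\pi^A(E'_X)}\cdot\frac{\pi^{A\cup B}(E'_Y)}{\pi^B(E'_Y)}\cdot\pi^{A\cup B}(D)\,.
\end{equation}

To bound the first factor, let $H$ be the event that each seam contains an open circuit around the torus at distance more than $3w/4$ from $A$. If $H$ fails, a dual path crosses the quarter of some seam that is next to $B$. Applying Lemma~\ref{lem:equil}(i) in the middle half of that quarter gives $\pi^A(H\mid E'_X)\ge\frac12$.

On $H$, condition on the two such circuits closest to $B$ and on all edges on their $B$-side. The law of the remaining edges is at most $q^2$ times the FK measure in which $A$ and both circuits are wired together. That measure dominates $\pi^{A\cup B}$ on these edges. Since $E'_X$ is decreasing,
\[
\tfrac12\pi^A(E'_X)\le\pi^A(E'_X\cap H)\le q^2\,\pi^{A\cup B}(E'_X)\,.
\]
Thus the first factor of~\eqref{eq:three} is at least $1/(2q^2)$, and by symmetry so is the second.

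For the third factor, split a central dual circle of each seam into $O(n/w)$ segments of length at most $w/100$. Lemma~\ref{lem:equil}(ii) and FKG give
\[
\pi^{A\cup B}(D)\ge\exp\big(-2\tau n-C(n/w)\log n\big)\,.
\]
Lemma~\ref{lem:hybrid} and~\eqref{eq:a-low} now yield
\[
\log\gap^{-1}\le2\tau n+C(n/w+\tau w)\log n+C(\log n)^3\,.\qedhere
\]
\end{proof}

\subsection{Lower bound}

\subsubsection*{Proof idea}
To obtain $2\tau n$ we need two interfaces that are far enough apart to decouple. A bottleneck defined by microscopic connectivity does not guarantee this. We therefore label boxes of side $w$ by their color, and track the projections onto the two axes of the boxes that are not of color $1$. When the larger projection is first nearly full, almost every line of boxes in one direction is crossed by two well-separated interfaces.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:low}]
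Let $N=\lfloor n/(w+2h+4)\rfloor$. Choose $N$ intervals of $w$ sites in $\Z/n\Z$, separated by at least $2h+4$ sites. Their products form an $N\times N$ array of boxes. Call a box \emph{red} if it has a left-right crossing by sites of color $1$. Call a row or column of the array \emph{occupied} if at least $8$ of its boxes are not red. Call it \emph{mixed} if, in addition, at least $8$ of its boxes are red.

Let $S$ be the set of spin configurations with at most $N-16$ occupied columns and at most $N-16$ occupied rows.

\emph{Step 1: the boundary of $S$.} One update changes the status of at most one box. So a configuration in $\partial S$ has exactly $N-16$ occupied columns, or exactly $N-16$ occupied rows. Suppose the former. There are $16$ unoccupied rows, and together they contain at most $112$ non-red boxes. A column with fewer than $8$ red boxes contains at least $9$ of these, so there are at most $12$ such columns. Hence on $\partial S$ at least $N-28$ columns are mixed, or at least $N-28$ rows are mixed.

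\emph{Step 2: the cost of a mixed column.} Work under $\bP$. Call a box \emph{good} if it contains no dual-open path of diameter at least $w/4$, and \emph{bad} otherwise. A good box has an open top-bottom crossing, and open left-right crossings of its upper and lower halves. All of them lie in one cluster, and the box is red exactly when this cluster has color $1$.

Consider a mixed column of boxes with fewer than $8$ bad boxes. It contains a good red box $Q$ and a good non-red box $Q'$. The middle rows of $Q$ and $Q'$ divide the strip of width $w$ containing the column into two rectangles. An open top-bottom crossing of either rectangle would join the crossing clusters of $Q$ and $Q'$, which have different colors. So each rectangle has a dual left-right crossing.

Because $Q$ and $Q'$ are good, these two dual crossings stay at distance at least $w/5$ from both middle rows. Passing to subpaths, we obtain two dual paths of diameter at least $w-2$. They lie in two rectangles of side at most $w+1$, at distance at least $w/3$ from each other.

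A mixed column thus forces one of two events in its strip: either $8$ of its boxes are bad, or there are two such paths. Apply Lemma~\ref{lem:equil}(i) successively, with a union bound over positions. Given all edges at distance more than $h+2$ from the strip, the probability that one of these events occurs is at most
\[
n^C\big(e^{-\tau w/4}\big)^8+n^C\big(e^{-\tau w}\big)^2=2n^Ce^{-2\tau w}\,.
\]

\emph{Step 3: conclusion.} Different strips are more than $h+2$ apart, and the same bound holds for rows. By Step 1,
\[
\mu(\partial S)\le2N^{28}\big(n^Ce^{-2\tau w}\big)^{N-28}\le\exp\big(-2\tau n+C\tau w+CN\log n\big)\,,
\]
where we used $Nw\ge n-O(w+Nh)$ and $\tau h=O(\log n)$.

By Lemma~\ref{lem:equil}(i), with probability $1-o(1)$ there is no dual-open path of diameter at least $w/4$ anywhere in $\T$. On this event all boxes are good and their crossing clusters coincide. The color of this cluster is uniform, so $\mu(S)=1/q+o(1)$. Now~\eqref{eq:cheeger} gives $\log\gap^{-1}\ge2\tau n-C\sqrt{\tau n}\,\log n$.
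\end{proof}

\end{document}
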